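\documentclass[12pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sh}{Sha}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\title{On Shafarevich's theorem and extreme values of Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

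\begin{document}

\begin{abstract}
Under the generalized Riemann hypothesis, the value at $1$ of an Artin $L$-function lies between two powers of $\log\log d$, where $d$ is the discriminant of the field. We show unconditionally that both bounds are attained, up to constant factors, for every non-trivial irreducible character of every finite solvable group. The main step is a quantitative form of Shafarevich's theorem. Given a finite solvable group $G$, we construct Galois extensions of group $G$ and of controlled discriminant whose Frobenius classes are prescribed at all but boundedly many primes of any finite set. If the primes are only required to split completely, there is no exception, and the discriminant is polynomial in their product. Applications to class numbers and to the least prime with a given Frobenius class follow.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

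\subsection{Main results} \label{ssec:main}

Given a finite group $G$, a {\it $G$-extension} of a number field $k$ is a Galois extension $F/k$ together with an isomorphism $\Gal(F/k)\cong G$. We write $d_F$ for the absolute value of the discriminant of $F$. If $k=\Qq$, every character $\chi$ of $G$ has an Artin $L$-function $L(s,\chi,F)$. For $\chi$ irreducible and non-trivial, a method going back to Littlewood (see \cite{Lit28, Duk03}) shows that the generalized Riemann hypothesis implies
\begin{equation} \label{eq:littlewood}
(\log\log d_F)^{\min_{g\in G}\re\chi(g)} \ll_G |L(1,\chi,F)| \ll_G (\log\log d_F)^{\chi(1)}.
\end{equation}
These bounds are expected to be optimal (see \cite[Conjecture 1.1]{ZZ26} for a recent general conjecture on such extreme values):

\begin{conjecture} \label{conj}
Let $G$ be a finite group and $\chi$ a non-trivial irreducible character of $G$. Each of the two bounds in \eqref{eq:littlewood} is attained, up to a constant factor, by infinitely many $G$-extensions of $\Qq$.
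\end{conjecture}

Conjecture \ref{conj} is a quantitative form of the inverse Galois problem. In effect, it asks for $G$-extensions whose Frobenius classes are prescribed at nearly all primes up to a power of $\log d_F$.

The case $G=\Zz/2\Zz$ is a theorem of Chowla (see \cite{Cho49}). Large values for the standard character of $S_n$ were obtained conditionally by Duke (see \cite{Duk03}), and unconditionally in \cite{Dai06} for $n=3$ and in \cite{LTZ24} for all $n$. The most general results we know of are those of Zaman and Zhao (see \cite[Theorems 1.3 and 1.4]{ZZ26}), which concern abelian groups and regular Galois groups over $\Qq$. It is not known whether all finite solvable groups, or even all finite $p$-groups, are regular over $\Qq$.

We prove Conjecture \ref{conj} for all solvable groups. In the next statement, $\log L(1,\chi,F)$ is the limit at $1$ of the logarithm defined by the Euler product.

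\begin{theorem} \label{thm:values}
Let $G$ be a non-trivial finite solvable group and $\mu$ a probability measure on $G$. There are infinitely many totally real $G$-extensions $F/\Qq$ such that
$$\log L(1,\chi,F)=\Big(\sum_{g\in G}\mu(g)\chi(g)\Big)\log\log\log d_F+O_G(1)$$
for all non-trivial irreducible characters $\chi$ of $G$ simultaneously. In particular, Conjecture \ref{conj} holds for $G$.
\end{theorem}

\noindent
The last assertion is the case of Dirac measures.

Solvable groups are Galois groups over every number field by Shafarevich's theorem (see \cite[\S9.6]{NSW08}). Theorem \ref{thm:values} rests on the following refinement of that result. For a finite set $S$ of places of a number field, set $\|S\|=2\prod_v Nv$, where $v$ runs over the finite places in $S$.

\begin{theorem} \label{thm:shaf}
Let $k$ be a number field and $G$ a finite solvable group. There is a constant $C=C(k,G)$ with the following property. Let $S$ be a finite set of primes of $k$, let $g_v\in G$ for $v\in S$, and let $b$ be the number of $v\in S$ with $g_v\neq1$. Then there is a $G$-extension $F/k$, unramified at the primes of $S$, such that

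\noindent
{\rm (1)} the archimedean places and the primes $v\in S$ with $g_v=1$ split completely in $F$,

\noindent
{\rm (2)} $\Frob_v$ is conjugate to $g_v$ for all $v\in S$, with at most $C$ exceptions,

\noindent
{\rm (3)} $\log d_F\leq C(1+b)^C\log\|S\|$.
\end{theorem}

In particular, any finite set $S$ of primes splits completely in a $G$-extension of discriminant at most $\|S\|^C$. Some exceptions must be allowed in (2), by Wang's counterexample to Grunwald's theorem.

Without a bound on the discriminant, solvable extensions with local conditions have been much studied. See \cite{CF21, FL22} for complete splitting. For general local conditions, see \cite{Neu79} for groups of order prime to the number of roots of unity of $k$, \cite{HW20} for supersolvable groups, and the preprint \cite{Dem26} for solvable groups. Bounds which are uniform in $S$ were known for abelian groups (see \cite{Wan15}) and for regular Galois groups (see \cite{DG12}).

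The proof of Theorem \ref{thm:shaf} (see \S\ref{sec:proof}) borrows two ideas from the proof of Shafarevich's theorem in \cite[Chapter IX]{NSW08}. One first works with a much larger group and then shrinks it to remove obstructions, and one uses the pigeonhole principle to make the decomposition groups at new ramified primes cyclic. The usual shrinking, which is based on the Chevalley--Warning theorem, may destroy non-trivial local conditions. We instead spread the local conditions over many copies of a $p$-group, and we shrink by merging copies after deleting very few of them. This satisfies a fixed proportion of the conditions at polynomial cost. We then twist by the solution obtained and repeat. Theorem \ref{thm:values} is deduced in \S\ref{sec:values}, with the help of a zero density theorem of Lemke Oliver, Thorner, and Zaman.

\subsection{Applications} \label{ssec:appl}

The following two consequences are proved in \S\ref{sec:appl}.

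\subsubsection{Class numbers and regulators}

Let $h_E$ and $R_E$ be the class number and the regulator of a number field $E$ of degree $n\geq2$. Under the generalized Riemann hypothesis, $h_ER_E/\sqrt{d_E}$ lies between constant multiples of $(\log\log d_E)^{-1}$ and $(\log\log d_E)^{n-1}$. Both orders of magnitude occur for every solvable Galois group:

\begin{corollary} \label{cor:class}
Let $n\geq2$ and let $G$ be a transitive solvable subgroup of $S_n$. For each $a\in\{-1,n-1\}$, there are infinitely many totally real fields $E$ of degree $n$ whose Galois closure has group $G$ and such that $h_ER_E\asymp_G\sqrt{d_E}\,(\log\log d_E)^a$.
\end{corollary}

\subsubsection{The least prime with a given Frobenius class}

Under the same hypothesis, every conjugacy class of $G$ is the Frobenius class in $F/k$ of a prime of norm $O((\log d_F)^2)$. In the opposite direction, we have:

\begin{corollary} \label{cor:least}
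Let $k$ be a number field and $G$ a non-trivial finite solvable group. There are $c>0$ and infinitely many $G$-extensions $F/k$ in which all primes of norm at most $c\log d_F$ split completely.
\end{corollary}

\section{Preliminaries} \label{sec:prelim}

We fix a number field $k$, with absolute Galois group $G_k$. For a place $v$ of $k$, we let $G_v\subseteq G_k$ be a decomposition group and, if $v$ is finite, $I_v\subseteq G_v$ its inertia group. All homomorphisms and cocycles are continuous. When a statement involves an integer $n$, the letter $C$ denotes a sufficiently large constant depending only on $k$ and $n$, which may change from line to line. A quantity is {\it bounded} if it is at most such a constant.

\subsection{Small primes} \label{ssec:primes}

Let $E/k$ be an extension of degree at most $n$ which is unramified outside a finite set $T$, and let $p\leq n$ be a prime number. The usual bound for the exponents of the different gives $d_E\leq\|T\|^C$. It also shows that the maximal abelian extension of $E$ of exponent $p$ which is unramified outside $T$ has conductor of norm at most $\|T\|^C$.

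We use the following form of Linnik's theorem, due to Weiss (see \cite{Wei83}, and \cite{TZ17} for an explicit version).

\begin{theorem} \label{thm:weiss}
Let $E$ be a number field and $\mathfrak m$ a modulus of $E$. There is $a>0$, depending only on $[E:\Qq]$, such that, for $X\geq(2d_EN\mathfrak m)^a$, every ray class modulo $\mathfrak m$ contains at least $X^{3/4}$ prime ideals of residue degree one and norm at most $X$.
\end{theorem}

\begin{lemma} \label{lem:primes}
Let $\Omega/k$ be a Galois extension of degree at most $n$, and $M/\Omega$ an abelian extension of exponent dividing a prime number $p\leq n$. Assume both are unramified outside a finite set $T$ of places of $k$. Let $\sigma\in\Gal(M/\Omega)$ and $X\geq\|T\|^C$. Then at least $X^{1/2}$ primes $q\notin T$ of $k$ of norm at most $X$ split completely in $\Omega$ and lie below a prime of $\Omega$ with Frobenius $\sigma$.
\end{lemma}

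\begin{proof}
Apply Theorem \ref{thm:weiss} to $\Omega$ and to a ray class with Artin symbol $\sigma$. Discard the $O(\log\|T\|)$ primes above $T$. Each remaining prime lies over a prime of $k$ which splits completely in $\Omega$, and at most $n$ of them lie over the same one.
\end{proof}

\subsection{Galois cohomology} \label{ssec:cohom}

Let $p$ be a prime number, $K/k$ a finite Galois extension of group $\Gamma$ with $\mu_p\subseteq K$, and $A$ a finite $\Ff_p[\Gamma]$-module. Set $A^*=\Hom(A,\mu_p)$. Let $\Sh^i(k,A)$ be the group of everywhere locally trivial classes in $H^i(k,A)$, and let $\langle\,,\rangle_v:H^1(k_v,A)\times H^1(k_v,A^*)\rightarrow\Ff_p$ be the local duality pairing.

\begin{lemma} \label{lem:PT}
{\rm (1)} We have $\dim\Sh^2(k,A)\leq\dim H^1(\Gamma,A^*)\leq|\Gamma|\dim A$.

\noindent
{\rm (2)} Let $T$ be a finite set of places containing the archimedean ones, those above $p$, and those ramified in $K$. For each place $v$, let $\xi_v\in H^1(k_v,A)$, and assume almost all $\xi_v$ are unramified. Suppose $\sum_v\langle\xi_v,\omega\rangle_v=0$ for every $\omega\in H^1(k,A^*)$ which is unramified outside $T$. Then there is $x\in H^1(k,A)$ such that $x_v=\xi_v$ for $v\in T$ and $x_v-\xi_v$ is unramified for $v\notin T$.
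\end{lemma}

\begin{proof}
Both parts follow from Poitou--Tate duality (see \cite[\S8.6]{NSW08}). The group $\Sh^2(k,A)$ is dual to $\Sh^1(k,A^*)$, which is contained in $H^1(\Gamma,A^*)$ by Chebotarev's theorem. This gives (1).

In the restricted products of the local cohomology groups, the images of $H^1(k,A)$ and $H^1(k,A^*)$ are exact annihilators of each other. Let $U$ be the open subgroup of families which are zero on $T$ and unramified elsewhere. The annihilator of $H^1(k,A)+U$ consists of the images of the global classes which are unramified outside $T$. Hence $(\xi_v)_v$ lies in $H^1(k,A)+U$, which is (2).
\end{proof}

\subsection{Zeros of Dedekind zeta functions} \label{ssec:zeros}

If $F/E$ is a Galois extension of number fields, then $\zeta_F/\zeta_E$ is entire by the Aramata--Brauer theorem. The same holds if the Galois closure of $F/E$ is solvable (see \cite{Uch75, vdW75}). We also need the following special case of the theorem of Lemke Oliver, Thorner, and Zaman on zero-free regions in families (see \cite[\S3]{LTZ24}). In their terminology, it is the case of intersection multiplicity one.

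\begin{theorem} \label{thm:LTZ}
Let $G$ be a finite group, $P$ a non-trivial normal subgroup of $G$, and $\varepsilon>0$. There are $\delta,a>0$, depending only on $|G|$ and $\varepsilon$, with the following property. Let $Y\geq1$, and let $\mathcal F$ be a set of $G$-extensions of $\Qq$ of discriminant at most $Y$. Assume they all have the same fixed field $K$ under $P$, and that any two of them have intersection $K$. Then, for all but at most $aY^\varepsilon$ fields $F\in\mathcal F$, the function $\zeta_F/\zeta_K$ has no zero with $\re s\geq1-\delta$ and $|\im s|\leq\log d_F$.
\end{theorem}

\section{Proof of Theorem \ref{thm:shaf}} \label{sec:proof}

The two tools described in \S\ref{ssec:main} are set up in \S\ref{ssec:shrink} and \S\ref{ssec:cyclic}, and combined in \S\ref{ssec:cocycles}. We treat embedding problems whose kernel is a $p$-group in \S\ref{ssec:embedding}, and conclude in \S\ref{ssec:end}.

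\subsection{Shrinking lemmas} \label{ssec:shrink}

Set $[m]=\{1,\dots,m\}$. A function $f$ from the set of subsets of $[m]$ to an $\Ff_p$-vector space can be written uniquely as $f(J)=\sum_{I\subseteq J}f_I$, and the coefficients $f_I$ are linear combinations of values of $f$. Say that $f$ has {\it degree at most} $\nu$ if $f_I=0$ for $|I|>\nu$. Equivalently, $f(J)$ is a polynomial of degree at most $\nu$ in the indicator variables of $J$. For example, a function which depends only on $J\cap I$ has degree at most $|I|$.

The first lemma is a form of the well-known fact that a non-zero function of low degree on the discrete cube cannot vanish on a large Hamming ball.

\begin{lemma} \label{lem:ball}
Let $f$ have degree at most $\nu$ and take values in a space of dimension $d$. If $f(\emptyset)=0$, there is $J\subseteq[m]$ with $f(J)=0$ and $m-|J|\leq(p-1)d\nu$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_d$ be the coordinates of $f$, and set $g(I)=\prod_i(1-f_i([m]\setminus I)^{p-1})$. Then $g$ has degree at most $(p-1)d\nu$, and $g([m])=1$. Choose $I$ minimal with $g_I\neq0$. We have $|I|\leq(p-1)d\nu$ and $g(I)=g_I\neq0$, so we may take $J=[m]\setminus I$.
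\end{proof}

For a group $P$, set $P^{(1)}=P$ and $P^{(\nu+1)}=(P^{(\nu)})^p[P^{(\nu)},P]$. Let now $P$ be a non-trivial finite $p$-group with an action of a finite group $\Gamma$, and let $e$ be the least integer with $P^{(e+1)}=1$. Let $P_m$ be the quotient of the free product of $m$ copies of $P$ by the $(e+1)$-th term of the above series. It is a finite $p$-group with an action of $\Gamma$. Its exponent divides $p^e$, hence $|P|$, and $P_1=P$. Set
$$A_m^\nu=P_m^{(\nu)}/P_m^{(\nu+1)}.$$
This is an $\Ff_p[\Gamma]$-module, which is central in $P_m/P_m^{(\nu+1)}$, and $A^1_m$ is the Frattini quotient of $P_m$.

If $r$ divides $m$, fix a map $u:[m]\rightarrow[r]$ whose fibers have $m/r$ elements. For $J\subseteq[m]$, let
$$\theta_J:P_m\longrightarrow P_r$$
be the $\Gamma$-equivariant homomorphism which maps the $j$-th copy of $P$ identically onto the $u(j)$-th copy if $j\in J$, and to $1$ otherwise. We use the same symbol for the maps induced by $\theta_J$.

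\begin{lemma} \label{lem:degree}
The function $J\mapsto\theta_J\in\Hom_\Gamma(A_m^\nu,A_r^\nu)$ has degree at most $\nu$ and vanishes at $\emptyset$.
\end{lemma}

\begin{proof}
Let $X_1$ be the union of the copies of $P$ in $P_m$, and let $X_{\nu+1}$ consist of the elements $x^p$ and $[x,g]$ with $x\in X_\nu$ and $g\in X_1$. By induction, the image of $X_\nu$ spans $A_m^\nu$. Moreover, each $x\in X_\nu$ lies in the subgroup generated by the copies indexed by some set $I$ with $|I|\leq\nu$. Then $\theta_J(x)$ depends only on $J\cap I$. Finally, $\theta_\emptyset$ is trivial.
\end{proof}

\subsection{Auxiliary primes} \label{ssec:cyclic}

The next lemma is a quantitative variant of \cite[(9.5.9)]{NSW08}, and its pigeonhole argument, due to Shafarevich and Neukirch, is taken from there. We write $\rec$ for the Artin map on the ideles of $K$.

\begin{lemma} \label{lem:cyclic}
Let $K\subseteq\Omega$ be Galois extensions of $k$ with $\mu_{2p}\subseteq K$. Let $T$ be a finite set of places of $k$ containing the archimedean ones, those above $p$, and those ramified in $\Omega$. Let $Q$ be a set of primes of $K$, not above $p$, which lie over distinct primes of $T$ that split completely in $K$. Let $\eta_1,\dots,\eta_h$ be ideles of $K$ with component $1$ outside $Q$. Assume $p,h,[\Omega:k]\leq n$, and that

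\noindent
$\bullet$ for each $w\in Q$, the components $\eta_{1,w},\dots,\eta_{h,w}$ are powers of one element of $K_w^*$,

\noindent
$\bullet$ each $\rec(\eta_j)$ is trivial on all cyclic extensions of $K$ of degree $p$ contained in $\Omega$.

\noindent
Then there are $\alpha_1,\dots,\alpha_h\in K^*$ and a set $R$ of primes of $k$, disjoint from $T$ and completely split in $\Omega$, such that $\|R\|\leq\|T\|^C$ and

\noindent
{\rm (1)} $\alpha_j/\eta_{j,w}\in K_w^{*p}$ for all $j$ and all $w$ above $T$,

\noindent
{\rm (2)} $p$ divides $\ord_w(\alpha_j)$ for all $j$ and all $w$ not above $T\cup R$,

\noindent
{\rm (3)} for each $q\in R$, there is at most one pair $(j,w)$ with $w\mid q$ and $\alpha_j\notin K_w^{*p}$.
\end{lemma}

\begin{proof}
Set $\Gamma=\Gal(K/k)$. The Hilbert symbols of order $p$ satisfy
\begin{equation} \label{eq:isotropic}
((\gamma\eta_i)_w,\eta_{j,w})_w=1
\end{equation}
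for all $i,j$, all $\gamma\in\Gamma$, and all places $w$. Indeed, $Q$ and $\gamma Q$ are disjoint if $\gamma\neq1$. If $\gamma=1$, use the first assumption and the equality $(x,x)_w=(x,-1)_w=1$, which holds as $-1\in K^{*p}$. The rest of the proof has four steps.

\vspace{2mm}

\noindent
(a) {\it Reduction to $h=1$.} Suppose $\alpha_1,\dots,\alpha_{j-1}$ and a corresponding set $R$ have been found. Replace $T$ by $T\cup R$, and adjoin to $\Omega$ the $p$-th roots of all $\gamma\alpha_i$ with $\gamma\in\Gamma$ and $i<j$. A character of order $p$ of the new group $\Gal(\Omega/K)$ is the product of a character of the old one, of order dividing $p$, and of Kummer characters of the $\gamma\alpha_i$. By (1) and \eqref{eq:isotropic}, it is trivial on $\rec(\eta_j)$. We may therefore apply the case $h=1$ to $\eta_j$. The resulting element $\alpha_j$ is a $p$-th power above the earlier auxiliary primes, and the earlier elements are $p$-th powers above the new ones. Hence (3) is preserved. From now on, $h=1$ and $\eta=\eta_1$.

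\vspace{2mm}

\noindent
(b) {\it A sequence of primes.} Let $M$ be the maximal abelian extension of $K$ of exponent $p$ which is unramified outside $T$. Let $\fq$ be a prime of $K$, not above $T$, with Frobenius $\rec(\eta)^{-1}$ in $M/K$. By class field theory, there is $\pi\in K^*$ such that $\pi/\eta_w\in K_w^{*p}$ for $w$ above $T$, $\ord_\fq(\pi)\equiv1 \bmod p$, and $\ord_w(\pi)\equiv0\bmod p$ for all other $w$.

We choose such pairs $(\fq_j,\pi_j)$ successively, for $1\leq j\leq2p^{|\Gamma|}+1$, over distinct primes $q_j$ of $k$ which split completely in $\Omega$. For $(i,\gamma)\neq(j,1)$, consider the $p$-th power residue symbol
$$\ell_{ij}(\gamma)=\Big(\frac{\gamma\pi_i}{\fq_j}\Big)\in\mu_p.$$
When choosing $\fq_j$, we may prescribe all $\ell_{ij}(\gamma)$ with $i<j$. To see this, let $E$ be generated over $K$ by the $p$-th roots of the $\gamma\pi_i$ with $i<j$. Among these radicals, only that of $\gamma\pi_i$ is ramified at $\gamma\fq_i$, and $M\Omega$ is unramified there. Hence the radicals are independent over $M\Omega$. Moreover, $\rec(\eta)$ is trivial on $M\cap\Omega$. Our requirements thus define an element of $\Gal(EM\Omega/\Omega)$, to which we apply Lemma \ref{lem:primes}. As the number of steps is bounded, we get $Nq_j\leq\|T\|^C$ for all $j$.

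View each $\ell_{ij}$ as a function $\Gamma\setminus\{1\}\rightarrow\mu_p$, and write such functions additively. Set $f^*(\gamma)=\gamma(f(\gamma^{-1}))$. The product formula for $(\gamma\pi_i,\pi_j)$ and \eqref{eq:isotropic} give $(\frac{\gamma\pi_i}{\fq_j})=(\frac{\pi_j}{\gamma\fq_i})$, that is,
$$\ell_{ij}=\ell_{ji}^*.$$
In particular, $s_i=\ell_{ii}$ satisfies $s_i^*=s_i$. It now suffices to find a set $I$ of indices and an integer $c$ such that
\begin{equation} \label{eq:goal}
c|I|\equiv1\bmod p\qquad\text{and}\qquad\sum_{i\in I}\ell_{ij}=0\ \text{ for all }j\in I.
\end{equation}
Indeed, $\alpha=\prod_{i\in I}\pi_i^c$ and $R=\{q_i:i\in I\}$ then satisfy (1) and (2), and $\alpha$ is a $p$-th power at $\gamma^{-1}\fq_j$ for all $j\in I$ and $\gamma\neq1$.

\vspace{2mm}

\noindent
(c) {\it The case of odd $p$.} Prescribe $\ell_{ij}=-s_i$ for $i<j$. There are $i<j$ with $s_i=s_j$, and then $\ell_{ji}=-s_i^*=-s_i$. Hence \eqref{eq:goal} holds with $I=\{i,j\}$ and $c=(p+1)/2$.

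\vspace{2mm}

\noindent
(d) {\it The case $p=2$.} We first show that $s_i(\gamma)=0$ if $\gamma$ has order $2$. Let $K_0$ be the fixed field of $\gamma$. The Kummer character of $\pi_i$ induces a homomorphism $\rho:G_{K_0}\rightarrow(\Zz/2\Zz)\wr(\Zz/2\Zz)$, whose restriction to $G_K$ is the pair of Kummer characters of $\pi_i$ and $\gamma\pi_i$. The target is dihedral of order $8$. Consider the obstruction, in the Brauer group of $K_0$, to lifting $\rho$ to the dihedral group of order $16$.

This obstruction vanishes wherever $\rho$ is unramified. At a place above $T$ which splits in $K$, one of the two Kummer characters is trivial. At a place above $T$ which does not split in $K$, both are trivial. In either case, the local image of $\rho$ is trivial or generated by a non-central involution. Such an involution lifts to an involution, so the obstruction vanishes above $T$. By reciprocity, it also vanishes at the only remaining place, which lies below $\fq_i$. If $s_i(\gamma)\neq0$, the local image there is the base group $(\Zz/2\Zz)^2$, and any local lift has dihedral image of order $8$. This is impossible: as $\mu_4\subseteq K_{\fq_i}$, every tame Galois extension of $K_{\fq_i}$ of exponent $4$ is abelian.

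Since $s_i=s_i^*$ vanishes on involutions, we can write $s_i=t_i+t_i^*$, with $t_i$ depending only on $s_i$. For $i<j$, prescribe $\ell_{ij}=t_i$ if there is no $i'$ with $i<i'<j$ and $s_{i'}=s_i$, and $\ell_{ij}=t_i^*$ otherwise. Some value $s=t+t^*$ is taken by at least three of the $s_i$. Let $i<j<l$ be the first three indices where it is taken. Then $\ell_{ij}=\ell_{jl}=\ell_{li}=t$ and $\ell_{ji}=\ell_{lj}=\ell_{il}=t^*$. With $I=\{i,j,l\}$ and $c=1$, each sum in \eqref{eq:goal} equals $s+t+t^*=0$.
\end{proof}

\subsection{Cocycles with values in a $p$-group} \label{ssec:cocycles}

\begin{proposition} \label{prop:blocks}
Let $P$ be a non-trivial $p$-group of order at most $n$. There is a positive integer $m$, depending only on $P$ and $n$, with the following property.

Let $K/k$ be a Galois extension of degree at most $n$ with $\mu_{2|P|}\subseteq K$, and let $\Gamma=\Gal(K/k)$ act on $P$. Let $S$ be a finite set of places containing the archimedean ones, those above $p$, and those ramified in $K$. Let $S_1,\dots,S_m$ be disjoint subsets of $S$, and let $z_v\in Z^1(G_v,P)$ for $v\in\bigcup_jS_j$. Assume that, for each $j$, the group $P$ is generated by the $z_v(G_v)$ with $v\in S_j$ completely split in $K$.

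Then there are $J_0\subseteq[m]$ with $|J_0|\geq m/2$ and a cocycle $z\in Z^1(G_k,P)$ such that

\noindent
{\rm (1)} $z|_{G_v}$ is cohomologous to $z_v$ for $v\in\bigcup_{j\in J_0}S_j$, and to $1$ for all other $v\in S$,

\noindent
{\rm (2)} $z$ is unramified outside a set $T\supseteq S$ with $\|T\|\leq\|S\|^C$.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{ssec:shrink}. Set $m_{3e}=1$. For $t=3e,\dots,1$, set
$$D_t=(p-1)(e+1)\,n\,|P_{m_t}|^2\qquad\text{and}\qquad m_{t-1}=6eD_tm_t.$$
We take $m=m_0$.

A {\it configuration} of size $r$ is a tuple $(N_1,\dots,N_r)$ of disjoint non-empty subsets of $[m]$, each with at most $m/r$ elements. It attaches to every $v\in S$ a {\it prescribed cocycle} $G_v\rightarrow P_r$. This is $z_v$, placed in the $i$-th copy of $P$, if $v\in S_j$ for some $j\in N_i$, and it is trivial if there is no such $i$. We start from the configuration of size $m_0$ made of singletons.

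Suppose we have a configuration of size $m_{t-1}$. Let $f$ be a function on the subsets of $[m_{t-1}]$, of degree at most $e+1$, with $f(\emptyset)=0$, and with values in a space of dimension at most $n|P_{m_t}|^2$. By Lemma \ref{lem:ball}, it has a zero $J$ whose complement has at most $D_t$ elements. To {\it shrink along $f$} is to pass to the configuration of size $m_t$ given by
$$N'_{i'}=\bigcup_{i\in J,\ u(i)=i'}N_i,$$
and to replace all cocycles under consideration by their images under $\theta_J$. The sets $N'_{i'}$ are non-empty, as $D_t<m_{t-1}/m_t$. The map $\theta_J$ sends the old prescribed cocycles to the new ones. At most $D_tm/m_{t-1}\leq m/(6e)$ elements of $[m]$ are lost.

Given a configuration of size $r$, a {\it solution of level $\nu$} consists of a cocycle $z:G_k\rightarrow P_r/P_r^{(\nu+1)}$ and a finite set $T\supseteq S$ such that

\noindent
$\bullet$ for $v\in S$, the restriction $z|_{G_v}$ is cohomologous to the reduction of the prescribed cocycle,

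\noindent
$\bullet$ every $v\in T\setminus S$ splits completely in $K$, and $z(G_v)$ is cyclic,

\noindent
$\bullet$ $z$ is unramified outside $T$.

\noindent
These properties are preserved by shrinking. The trivial cocycle and $T=S$ form a solution of level $0$. We show below how to pass from level $\nu-1$ to level $\nu$, by shrinking three times and raising $\|T\|$ to a bounded power. At level $e$, we then have a configuration $(J_0)$ of size $1$ with $|J_0|\geq m-3e\cdot m/(6e)=m/2$, and the proposition follows.

So let $(z,T)$ be a solution of level $\nu-1$. At each stage, $r$ denotes the current size, $r'$ the next one, and $A=A_r^\nu$.

\vspace{2mm}

\noindent
(a) {\it Existence of a lift.} For every place $v$, we choose a lift $y_v:G_v\rightarrow P_r/P_r^{(\nu+1)}$ of $z|_{G_v}$. For $v\in S$, we take it cohomologous to the reduction of the prescribed cocycle. For $v\in T\setminus S$, we take a homomorphism with cyclic image. This is possible by Kummer theory, since $\mu_{|P|}\subseteq k_v$. For $v\notin T$, we take it unramified.

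The obstruction $o\in H^2(k,A)$ to lifting $z$ thus lies in $\Sh^2(k,A)$. By Lemmas \ref{lem:PT}(1) and \ref{lem:degree}, we may shrink along $J\mapsto\theta_J(o)\in\Sh^2(k,A^\nu_{r'})$. After this, $z$ has a global lift $y:G_k\rightarrow P_r/P_r^{(\nu+1)}$.

\vspace{2mm}

\noindent
(b) {\it Correction on $T$.} Write $y_v=\xi_v\cdot y|_{G_v}$ with $\xi_v\in Z^1(G_v,A)$. Almost all $\xi_v$ are unramified, so $\lambda(\omega)=\sum_v\langle\xi_v,\omega\rangle_v$ defines a linear form on $H^1(k,A^*)$. We shrink along the function which sends $J$ to the linear form $\lambda\circ\theta_J^*$ on $H^1(\Gamma,(A^\nu_{r'})^*)$. After this, $\lambda$ vanishes on $H^1(\Gamma,A^*)$.

Let $W\subseteq H^1(k,A^*)$ be the group of classes which are unramified outside $T$. Let $M$ be the maximal abelian extension of $K$ of exponent $p$ which is unramified outside $T$. Restriction embeds $W/H^1(\Gamma,A^*)$ into $\Hom(\Gal(M/K),A^*)$. Fix an isomorphism $\mu_p\cong\Ff_p$ and a basis $(a_i)_i$ of $A$. There are then $\sigma_i\in\Gal(M/K)$ with
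$$\lambda(\omega)=\sum_i\omega(\sigma_i)(a_i)\qquad(\omega\in W).$$
Lemma \ref{lem:primes} provides distinct primes $q_i\notin T$ of norm at most $\|T\|^C$ which split completely in $K$, and primes $\fq_i\mid q_i$ of $K$ with Frobenius $\sigma_i$. Identify $k_{q_i}$ with $K_{\fq_i}$. By local duality, there is $\epsilon_i\in\Hom(G_{q_i},\Ff_p)$ such that $\langle\epsilon_ia_i,\omega\rangle_{q_i}=-\omega(\sigma_i)(a_i)$ for all $\omega\in W$.

Add $\epsilon_ia_i$ to $\xi_{q_i}$ for each $i$. The family obtained is orthogonal to $W$, so Lemma \ref{lem:PT}(2) applies. Multiply $y$ by a cocycle representing the class given by that lemma. Now $y|_{G_v}$ is cohomologous to $y_v$ for $v\in T$, the cocycle $y$ is unramified outside $T_1=T\cup\{q_i\}_i$, and $y=\epsilon_ia_i$ on $I_{q_i}$.

\vspace{2mm}

\noindent
(c) {\it Removal of the primes $q_i$.} The groups $y(G_{q_i})$ need not be cyclic, so we trade the $q_i$ for other primes. Let $\beta_i\in K_{\fq_i}^*$ have Kummer character $\epsilon_i$, and view it as an idele. Let $\overline y:G_K\rightarrow A_r^1$ be the homomorphism induced by $y$. By Lemma \ref{lem:degree}, the function
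$$J\longmapsto\sum_i\theta_J(a_i)\otimes\theta_J\big(\overline y(\rec(\beta_i))\big)\in A_{r'}^\nu\otimes A_{r'}^1$$
has degree at most $\nu+1$. We shrink along it, and keep the notation $a_i$ for the image of $a_i$. Let $(a'_j)_j$ be a basis of the new module $A$. Write $a_i=\sum_jc_{ij}a'_j$ with $c_{ij}\in\Zz$, and set $\eta_j=\prod_i\beta_i^{c_{ij}}$. The vanishing of the above tensor means that $\overline y(\rec(\eta_j))=0$ for every $j$.

Let $\Omega$ be the fixed field of the kernel of $y|_{G_K}$. It is Galois over $k$, of bounded degree, and unramified outside $T_1$. The sets of the configuration are non-empty, so our assumption on the $S_j$ shows that $\overline y$ is onto. Hence $\Gal(\Omega/K)=P_r/P_r^{(\nu+1)}$, and every character of order $p$ of this group factors through $\overline y$. Lemma \ref{lem:cyclic} therefore applies to $T_1$, $Q=\{\fq_i\}_i$, and the $\eta_j$. It yields elements $\alpha_j\in K^*$, with Kummer characters $\kappa_j\in\Hom(G_K,\Ff_p)$, and a set $R$. Let $x$ be a cocycle representing
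$$\sum_j\cores_{K/k}(\kappa_ja'_j)\in H^1(k,A),$$
and set $z'=x^{-1}y$.

We compute $x$ locally with the double coset formula. For $v\in T$, all $\kappa_j$ are trivial above $v$, so $z'|_{G_v}$ is cohomologous to $y_v$. On $G_{q_i}$, we have $x=\sum_jc_{ij}\epsilon_ia'_j=\epsilon_ia_i$, so $z'$ is unramified at $q_i$. For $q\in R$, the cocycle $y$ is trivial on $G_q$ and, by Lemma \ref{lem:cyclic}(3), at most one term of the formula is non-zero. Hence $z'(G_q)$ is cyclic. At all other primes, $x$ and $y$ are unramified. Thus $(z',T\cup R)$ is a solution of level $\nu$, and $\|T\cup R\|\leq\|T\|^C$.
\end{proof}

\subsection{Embedding problems whose kernel is a $p$-group} \label{ssec:embedding}

In this subsection, $G$ is a finite group, $P$ is a non-trivial normal $p$-subgroup of $G$, and $n=2|G|^2$. We let $m$ be the integer of Proposition \ref{prop:blocks}. Two homomorphisms to $G$ are {\it equivalent} if they are conjugate under $P$. We are given

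\noindent
$\bullet$ a homomorphism $\varphi:G_k\rightarrow G$ which is unramified outside a finite set of places $T$,

\noindent
$\bullet$ a subset $B\subseteq T$ and, for $v\in B$, a homomorphism $\varphi_v:G_v\rightarrow G$ congruent to $\varphi|_{G_v}$ modulo $P$.

\noindent
A {\it modification} of $\varphi$ is a homomorphism $\varphi':G_k\rightarrow G$, congruent to $\varphi$ modulo $P$, such that $\varphi'|_{G_v}$ is equivalent to $\varphi|_{G_v}$ for $v\in T\setminus B$, and to one of $\varphi|_{G_v}$, $\varphi_v$ for $v\in B$. It is {\it correct} at $v\in B$ if $\varphi'|_{G_v}$ is equivalent to $\varphi_v$.

\begin{proposition} \label{prop:round}
Let $X\geq\|T\|^C$. There are at least $X^{1/3}$ pairwise disjoint finite sets $\mathcal Q$ of primes of norm greater than $X^{1/4}$ and, for each of them, a modification $\varphi_{\mathcal Q}$ of $\varphi$ such that

\noindent
{\rm (1)} $P$ is generated by the groups $\varphi_{\mathcal Q}(I_q)$ with $q\in\mathcal Q$,

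\noindent
{\rm (2)} $\varphi_{\mathcal Q}$ is unramified outside a set $T'\supseteq T$ with $\|T'\|\leq X^C$,

\noindent
{\rm (3)} if $|B|\geq m$, then $\varphi_{\mathcal Q}$ is correct at $|B|/4$ places of $B$ at least.
\end{proposition}

\begin{proof}
We may add to $T$ the archimedean places and those above $p$. Let $K$ be obtained by adjoining $\mu_{2|P|}$ to the fixed field of $\ker(\varphi)$. Let $\Gal(K/k)$ act on $P$ by conjugation through $\varphi$. Then $z\mapsto z\varphi$ is a bijection from $Z^1(G_k,P)$ to the set of homomorphisms congruent to $\varphi$ modulo $P$. Cohomologous cocycles correspond to equivalent homomorphisms, and the same holds locally. For $v\in B$, define $z_v$ by $\varphi_v=z_v\varphi|_{G_v}$.

By Lemma \ref{lem:primes}, at least $X^{1/2}$ primes outside $T$ of norm at most $X$ split completely in $K$. Only $O(X^{1/4})$ of them have norm at most $X^{1/4}$. From the others, form at least $X^{1/3}$ disjoint sets $\mathcal Q=\{q_{j,g}:j\in[m],\,g\in P\}$ of $m|P|$ primes each. For $q=q_{j,g}$, let $z_q:G_q\rightarrow P$ be a homomorphism with $z_q(G_q)=z_q(I_q)=\langle g\rangle$. It exists since $\mu_{|P|}\subseteq k_q$.

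Divide $B$ into sets $B_1,\dots,B_m$ with at least $\lfloor|B|/m\rfloor$ elements each. Apply Proposition \ref{prop:blocks} with $S=T\cup\mathcal Q$ and $S_j=B_j\cup\{q_{j,g}:g\in P\}$, and set $\varphi_{\mathcal Q}=z\varphi$. Then (2) holds. As $J_0\neq\emptyset$, the groups in (1) generate $P$ modulo its Frattini subgroup, hence they generate $P$. Finally, $\varphi_{\mathcal Q}$ is correct at $(m/2)\lfloor|B|/m\rfloor$ places at least, and this number is at least $|B|/4$ if $|B|\geq m$.
\end{proof}

\begin{theorem} \label{thm:embedding}
There is a modification of $\varphi$ whose image contains $P$, which is correct at all but at most $m$ places of $B$, and which is unramified outside a set $T'\supseteq T$ with
$$\log\|T'\|\leq C(1+|B|)^C\log\|T\|.$$
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:round} with $X=\|T\|^C$. Replace $\varphi$ by one of the modifications obtained, $T$ by $T'$, and $B$ by the set of places of $B$ at which this modification is not correct. Repeat as long as $|B|\geq m$. Each round with $|B|\geq m$ multiplies $|B|$ by at most $3/4$, so there are $O(\log(2+|B|))$ rounds. Each round multiplies $\log\|T\|$ by a bounded factor. This factor is the same for all rounds, since $G$ and $P$ do not change.
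\end{proof}

\subsection{Proof of Theorem \ref{thm:shaf}} \label{ssec:end}

We use induction on $|G|$, the case $G=1$ being clear. If $G\neq1$, its Fitting subgroup is not contained in its Frattini subgroup. Hence there are a non-trivial normal $p$-subgroup $P$ and a proper subgroup $H$ with $G=PH$. Set $\widetilde G=P\rtimes H$. Multiplication defines an epimorphism $\widetilde G\rightarrow G$ which is injective on $P$. Lift each $g_v$ to $(f_v,h_v)\in\widetilde G$, with $(f_v,h_v)=(1,1)$ if $g_v=1$.

Let $K/k$ be an $H$-extension given by the induction hypothesis for the elements $h_v$, and let $\varphi:G_k\rightarrow H\subseteq\widetilde G$ be the corresponding homomorphism. Let $T$ consist of $S$, the archimedean places, and the primes ramified in $K$. Then $\log\|T\|\leq C(1+b)^C\log\|S\|$. Let $B$ be the set of all $v\in S$ such that $g_v\neq1$ and $\varphi(\Frob_v)=u_vh_vu_v^{-1}$ for some $u_v\in H$. For $v\in B$, let $\varphi_v$ be the unramified homomorphism which sends $\Frob_v$ to $u_v(f_v,h_v)u_v^{-1}$.

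Theorem \ref{thm:embedding}, applied to $\widetilde G$, yields a modification $\varphi'$ of $\varphi$ and a set $T'$. The image of $\varphi'$ contains $P$ and maps onto $H$, so $\varphi'$ is onto. Let $F/k$ be the $G$-extension defined by the composition of $\varphi'$ with $\widetilde G\rightarrow G$. By the definition of a modification, $F/k$ is unramified at the primes of $S$ and satisfies (1). There are at most $m$ more exceptions to (2) than there were for $K$. Finally, as $|B|\leq b$, we have $\log d_F\leq C\log\|T'\|\leq C(1+b)^C\log\|S\|$. \qed

\section{Extreme values of Artin $L$-functions} \label{sec:values}

From now on, and until the end of this section, $k=\Qq$ and all constants depend only on $G$. In \S\ref{ssec:zerofree}, we arrange that the fields of Theorem \ref{thm:shaf} have a wide zero-free region. Theorem \ref{thm:values} is then proved in \S\ref{ssec:values}.

\subsection{A zero-free region} \label{ssec:zerofree}

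\begin{proposition} \label{prop:zerofree}
Let $G$ be a finite solvable group. There is $\delta\in(0,1/2)$ such that the field $F$ of Theorem \ref{thm:shaf} can be chosen so that $\zeta_F/\zeta_\Qq$ has no zero in the region
\begin{equation} \label{eq:box}
\re s\geq1-\delta,\qquad|\im s|\leq\log\|S\|,
\end{equation}
and so that $d_F\geq\|S\|$ if $G\neq1$.
\end{proposition}

\begin{proof}
We add one step to the induction of \S\ref{ssec:end}, whose notation we keep. We may assume that $\zeta_K/\zeta_\Qq$ has no zero in \eqref{eq:box}. Apply Proposition \ref{prop:round} once more, to $\varphi'$ and $T'$, with $B=\emptyset$ and $X=\|T'\|^{a}$, where $a\geq4$ is a large constant. Each $\varphi'_{\mathcal Q}$ is onto $\widetilde G$ and is equivalent to $\varphi'$ at all places of $T'$. It defines a $\widetilde G$-extension $F_{\mathcal Q}/\Qq$ whose fixed field under $P$ is $K$. We have $d_{F_{\mathcal Q}}\leq X^{C_0}$, where $C_0$ does not depend on $a$.

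Suppose $F_{\mathcal Q}\cap F_{\mathcal Q'}\neq K$. The Galois group of this intersection over $K$ is a non-trivial quotient of $\Gal(F_{\mathcal Q'}/K)=P$. By Proposition \ref{prop:round}(1), some prime of $\mathcal Q'$ therefore divides $d_{F_{\mathcal Q}}$. These primes exceed $X^{1/4}$ and the sets $\mathcal Q'$ are disjoint. Hence, for a given $\mathcal Q$, there are at most $4C_0$ such sets $\mathcal Q'$. We can thus select at least $X^{1/3}/(4C_0)$ of our fields, any two of which have intersection $K$.

Apply Theorem \ref{thm:LTZ} to these fields, with $Y=X^{C_0}$ and $\varepsilon=1/(4C_0)$. There are $O(X^{1/4})$ exceptions. As $X\geq2^a$, some field $\widetilde F=F_{\mathcal Q}$ is not an exception, provided $a$ is large enough. Let $F\subseteq\widetilde F$ be the corresponding $G$-extension. It satisfies the conclusions of Theorem \ref{thm:shaf}, with a larger constant $C$. Since $P$ injects into $G$, some prime of $\mathcal Q$ ramifies in $F$, and so $d_{\widetilde F}\geq d_F\geq X^{1/4}\geq\|S\|$. After decreasing $\delta$, the function
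$$\frac{\zeta_{\widetilde F}}{\zeta_K}\cdot\frac{\zeta_K}{\zeta_\Qq}=\frac{\zeta_{\widetilde F}}{\zeta_F}\cdot\frac{\zeta_F}{\zeta_\Qq}$$
has no zero in \eqref{eq:box}. Both factors on the right are entire, so neither of them vanishes there.
\end{proof}

\subsection{Proof of Theorem \ref{thm:values}} \label{ssec:values}

Let $y$ be large, and let $S$ be the set of prime numbers up to $y$. Then $\log\|S\|\asymp y$. By Mertens' theorem, we can divide $S$ into consecutive intervals, and thereby choose elements $g_p\in G$, so that
$$\sum_{p\leq y,\ g_p=g}\frac1p=\mu(g)\log\log y+O(1)\qquad(g\in G).$$
Let $F$ be the totally real $G$-extension given by Proposition \ref{prop:zerofree}. We have $y\ll\log d_F\ll y^C$. Hence $d_F$ tends to infinity with $y$, and
\begin{equation} \label{eq:logs}
\log\log\log d_F=\log\log y+O(1).
\end{equation}

We claim that, for every non-trivial irreducible character $\chi$ of $G$,
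\begin{equation} \label{eq:short}
\log L(1,\chi,F)=\sum_{p\leq y}\frac{\chi(\Frob_p)}{p}+O(1).
\end{equation}
Consider the characters $\Ind_Z^G\psi$, where $Z$ is a cyclic subgroup of $G$ and $\psi$ is a non-trivial linear character of $Z$. A class function which is orthogonal to all of them is constant on every cyclic subgroup, hence constant. Therefore $\chi$ is a linear combination of these characters. Both sides of \eqref{eq:short} are linear in $\chi$, so it suffices to prove \eqref{eq:short} for $\Ind_Z^G\psi$. Its $L$-function is an entire Hecke $L$-function $L(s,\psi)$ of the field $F^Z$. In the factorization
$$\frac{\zeta_F(s)}{\zeta_\Qq(s)}=\frac{\zeta_{F^Z}(s)}{\zeta_\Qq(s)}\prod_{\psi'\neq1}L(s,\psi'),$$
all factors are entire (see \S\ref{ssec:zeros}). Hence $L(s,\psi)$ has no zero in \eqref{eq:box}.

We now follow Littlewood's argument. Set $\tau=\log\|S\|-2$. The convexity bound and the Borel--Carath\'eodory theorem give $\log L(s,\psi)\ll\log d_F$ for $\re s\geq1-\delta/2$ and $|\im s|\leq\tau$. For $\re s>1$, write $\log L(s,\psi)=\sum_jc_jj^{-s}$. The coefficients $c_j$ are bounded and supported on prime powers, and $c_p=(\Ind_Z^G\psi)(\Frob_p)$ for $p\in S$. Set $x=(\log d_F)^{2/\delta}$, so that $y\leq x\leq y^C$. We have
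$$\sum_j\frac{c_j}{j}\exp(-j/x)=\frac1{2\pi i}\int_{\re s=1}\log L(1+s,\psi)\,\Gamma(s)\,x^s\,ds,$$
where $\Gamma(s)$ is Euler's function. Move the part of the contour with $|\im s|\leq\tau$ to the line $\re s=-\delta/2$. The residue at $0$ is $\log L(1,\psi)$. The new vertical segment contributes $O(x^{-\delta/2}\log d_F)=O(1)$. By Stirling's formula, the rest of the contour contributes $O(x\exp(-\tau)\log d_F)=O(1)$. On the left-hand side, the prime powers which are not primes contribute $O(1)$, and so do the primes greater than $y$, as $x\leq y^C$. Removing the weights $\exp(-p/x)$ for $p\leq y$ also costs $O(1)$. This proves \eqref{eq:short}.

Finally, $\chi(\Frob_p)=\chi(g_p)$ for all but boundedly many $p\leq y$. The right-hand side of \eqref{eq:short} is therefore $\sum_g\mu(g)\chi(g)\log\log y+O(1)$, and we conclude with \eqref{eq:logs}. \qed

\section{Class numbers and least primes} \label{sec:appl}

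\subsection{Proof of Corollary \ref{cor:class}}

Let $\chi$ be the permutation character of $G$ minus the trivial character. As $G$ is transitive, $\chi$ has no trivial constituent. There is $g\in G$ with $\chi(g)=a$: take $g=1$ if $a=n-1$, and an element without fixed point, which exists by Jordan's theorem, if $a=-1$. Apply Theorem \ref{thm:values} to the Dirac measure at $g$, and let $E\subseteq F$ be the fixed field of a point stabilizer. The class number formula gives
$$\frac{2^{n-1}h_ER_E}{\sqrt{d_E}}=L(1,\chi,F)\asymp_G(\log\log d_F)^a.$$
The same primes ramify in $E$ and in $F$, so $\log d_E\asymp_G\log d_F$. \qed

\subsection{Proof of Corollary \ref{cor:least}}

Apply Theorem \ref{thm:shaf} to the set $S$ of all primes of $k$ of norm at most $y$, with all $g_v$ equal to $1$. These primes split completely in $F$, and $\log d_F\leq C\log\|S\|\ll y$. By Chebotarev's theorem, a given field $F\neq k$ occurs only for bounded $y$. We thus get infinitely many fields as $y$ tends to infinity. \qed

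\section{Concluding remarks}

\noindent
(1) Our proof does not locate the exceptional primes in Theorem \ref{thm:shaf}(2). If the bound on the discriminant is dropped, they can be confined to a finite set which depends only on $k$ and $G$. Indeed, call a family $(g_v)_{v\in S}$ {\it bad} if no $G$-extension is unramified with these Frobenius classes at all $v\in S$. The union of more than $C$ bad families with disjoint supports would contradict Theorem \ref{thm:shaf}. Hence a maximal collection of bad families with disjoint supports is finite, and every bad family meets the union of their supports.

\vspace{2mm}

\noindent
(2) The local conditions in Theorem \ref{thm:embedding} may be ramified, even wildly. Taking $G=P$ and $\varphi=1$, we see that arbitrary local conditions for a finite $p$-group can be met at all but boundedly many places, with the bound of Theorem \ref{thm:shaf}(3). For general solvable groups, we only treat unramified conditions, because a ramified homomorphism $G_v\rightarrow G$ need not lift to the group $P\rtimes H$ of \S\ref{ssec:end}.

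\vspace{2mm}

\noindent
(3) Theorem \ref{thm:values} gives the order of magnitude of the extreme values, but not the optimal constants in \eqref{eq:littlewood}. It says nothing about non-solvable groups, for which Conjecture \ref{conj} contains the inverse Galois problem.

\end{document}
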